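\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\br}[1]{\langle #1 \rangle}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title{Bounds on the critical exponents of an elastic interface driven through a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an interface over $\Z^d$ that is driven through a bounded random force field and has an elastic interaction of order $\alpha\in(0,2]$. Phase boundaries and crack fronts correspond to $\alpha=1$, and the quenched Edwards--Wilkinson equation to $\alpha=2$. We show that the critical exponents of the depinning transition are finite, in every dimension and for every strength of the disorder. The roughness, correlation length and velocity exponents obey $\zeta\le 3\alpha/4$, $\nu\le 4/\alpha$ and $\beta\le 1+4d/\alpha$. For sufficiently small $\alpha$ we prove that the critical interface has bounded fluctuations, which confirms the mean-field value $\zeta=0$.
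\end{abstract}

\section{Introduction}

Phase boundaries, crack fronts and dislocations in a real material have to move past defects whose positions and strengths are irregular. Under a small load they come to rest. As the load approaches a threshold $F^*$ they roughen and advance in larger and larger jumps, and beyond $F^*$ they slide. This paper is concerned with the neighborhood of the threshold.

In physics, depinning is treated as a critical phenomenon~\cite{NSTL,NF}. A length $\ell\sim|F-F^*|^{-\nu}$ is expected to diverge at the threshold. On this length the interface should fluctuate by $\ell^\zeta$, and above the threshold its velocity should grow like $(F-F^*)^\beta$. If the elastic force has the symbol $|k|^\alpha$, the theory predicts that $\nu=1/(\alpha-\zeta)$, and that $\zeta=0$ when the dimension $d$ of the interface exceeds $2\alpha$. Below this dimension the exponents are estimated by renormalization group expansions~\cite{LWC} and by simulation; for instance $\zeta\approx0.39$ when $d=\alpha=1$~\cite{RK}. A standard way to measure them is to pull the interface by a spring of small stiffness $\kappa$, which imposes the length $\ell=\kappa^{-1/\alpha}$~\cite{RLW}. Then $\ell^\zeta$ is the fluctuation of the height, and $\ell^{-1/\nu}$ is the distance of the mean spring force from $F^*$. We use the exponents in this sense.

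A linear calculation due to Larkin~\cite{Larkin} shows what is at stake. Suppose that the defects exert independent forces of unit variance which do not depend on the position of the interface. The height then has a variance of order
\begin{equation}\label{eq:larkin}
\int_{|k|\le1}\frac{\mathrm{d}k}{(\kappa+|k|^\alpha)^2},
\end{equation}
so that $\zeta=\max\{\alpha-d/2,0\}$. Pinning, however, comes precisely from the dependence on the position. The interface then has many equilibria, it selects the forces that it feels, and a change in one defect can set all of it in motion. The maximum principle bounds the height by $C/\kappa$, which says only that $\zeta\le\alpha$ and gives no information on $\nu$. The question we answer is whether $\zeta<\alpha$, and whether $\nu$ and $\beta$ are finite.

The model, set up in Section~2, is the equation
\begin{equation}\label{eq:model}
g_t(x,t)=-\A g(x,t)+\varphi(x,g(x,t))+F,\qquad g(x,0)=0,\qquad x\in\Z^d,
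\end{equation}
where $\A$ is a lattice operator such as $(-\Delta)^{\alpha/2}$ and the functions $\varphi(x,\cdot)$ are independent, stationary and bounded. Dondl and Bhattacharya~\cite{DB} derived the continuum version with $\alpha=1$ for martensitic phase boundaries. For periodic $\varphi$, following Dirr and Yip~\cite{DY}, they obtained the stick-slip law from the comparison principle. Stationary solutions block the interface, travelling solutions carry it along, and the velocity is unique because one solution cannot overtake another. We carry this scheme over to random media. The travelling solutions are replaced by solutions pulled by a spring, and the main work is to show that the spring force is nearly constant.

The rigorous literature on random media has concentrated on forces far from the threshold. Pinning at small force was proved in~\cite{DDS} for the Laplacian and in~\cite{DST,DJ} for the fractional Laplacian. For large force, absence of stationary solutions and positive speed were proved in~\cite{CDL,DS1,DS2}; the last of these works treats a lattice equation of the form~\eqref{eq:model}. Bodineau and Teixeira~\cite{BT} gave a finite-size criterion for positive speed, verified it up to the threshold for a planar Lipschitz model, and pointed to the lack of a mathematical understanding of the critical region. The recent results of Fischer and Ingmanns~\cite{FI1,FI2} on curvature flow hold under a ballisticity condition, away from the transition. The convergence of finite-size critical forces has been studied numerically~\cite{KBFR}. To our knowledge, no bound $\zeta<\alpha$, $\nu<\infty$ or $\beta<\infty$ has been established for~\eqref{eq:model}.

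In Section~3 we show that the height fluctuates by at most $C\kappa^{-3/4}$, for every elastic kernel and every pulling speed (Theorem~\ref{thm:rough}). Thus $\zeta\le3\alpha/4$. For a line with short-range elasticity this is the exponent in~\eqref{eq:larkin}, and it is optimal in our class of media. For $\alpha=1$ it says that the critical interface has vanishing slope on the length $\ell$. The proof reveals the medium layer by layer and absorbs the effect of each layer by shifting the part that is still hidden. We then show that the fluctuations stay bounded if $\alpha$ is small (Theorem~\ref{thm:flat}). The underlying invariance is the statistical tilt symmetry of the physics literature~\cite{NF}. It has been used rigorously for energy minimizers~\cite{DEHP}, but a driven interface is in general not a minimizer. Martingale bounds for passage times go back to Kesten~\cite{Kesten}, and the medium is revealed in shells, for a counting argument, in~\cite{DS2}.

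In Section~4 we prove that the spring force converges at a rate corresponding to $\nu\le4/\alpha$ (Theorem~\ref{thm:kinetic}), and that its limit governs the motion at constant force (Theorem~\ref{thm:speed}). Section~5 contains the resulting power laws. Up to logarithms, the interface stops within a distance $\delta^{-3}$ at the force $F^*-\delta$, and its speed is at least $\delta^{1+4d/\alpha}$ at the force $F^*+\delta$ (Theorems~\ref{thm:below} and~\ref{thm:above}). Except for $\zeta=0$ at small $\alpha$, these are upper bounds on the exponents. We do not determine their values for $\alpha=1$ or $2$, and we do not treat the continuum equation.

\section{A model of an interface in a random medium}

\subsection{The elastic force and the defects}

The elastic force is given by
\[
\A g(x)=\sum_{z\in\Z^d}J(z)\bigl(g(x)-g(x+z)\bigr).
\]

\begin{hypothesis}\label{hyp:J}
The kernel $J$ is nonnegative and even, $J(0)=0$ and $\sum_zJ(z)=1$. There are $\alpha\in(0,2]$ and $C_0$ such that $\sum_zJ(z)\min\{1,|z|^2/r^2\}\le C_0r^{-\alpha}$ for all $r\ge1$.
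\end{hypothesis}

After normalization, this covers the lattice Laplacian and its fractional powers $(-\Delta)^{\alpha/2}$, as well as the kernels $|z|^{-d-\alpha}$ with $\alpha<2$.

\begin{hypothesis}\label{hyp:phi}
The random functions $\varphi(x,\cdot)\colon\R\to\R$, $x\in\Z^d$, are independent and identically distributed, and their law is invariant under translations of $\R$. They have a common deterministic Lipschitz constant and satisfy $|\varphi|\le M$, where $M\ge1$.
\end{hypothesis}

Both hypotheses are assumed throughout. No mixing in the direction of propagation is required. Unless they are called absolute, the constants $C,c>0$ may depend on $d$, $\alpha$, $J$ and $M$.

\subsection{Driving by a spring}

Fix a stiffness $\kappa\in(0,1]$ and a speed $v\ge0$. We write $\A_\kappa=\kappa+\A$. Its inverse $G$ on $\ell^\infty(\Z^d)$ is the convolution with $\sum_{i\ge0}(1+\kappa)^{-i-1}J^{*i}$, a nonnegative even kernel of mass $1/\kappa$.

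By a \emph{medium} we mean a bounded function $f(x,y)$ on $\Z^d\times\R$ that is Lipschitz in $y$, uniformly in $x$. For $h\colon\Z^d\to\R$ put $\tau_hf(x,y)=f(x,y+h(x))$. By Hypothesis~\ref{hyp:phi}, $\tau_h\varphi$ has the law of $\varphi$ for every deterministic $h$. Consider the equation
\begin{equation}\label{eq:spring}
g_t=-\A g-\kappa(g-vt)+f(x,g),\qquad (x,t)\in\Z^d\times\R .
\end{equation}
Its solutions and supersolutions are always required to have $g-vt$ bounded. The next proposition describes the state reached by an interface that has been pulled from far behind.

\begin{proposition}[The least solution]\label{prop:least}
Equation~\eqref{eq:spring} has a solution $U[f]$ that lies below every supersolution. It has the following properties.\\
i) $\inf f-v\le\kappa(U[f]-vt)\le\sup f-v$.\\
ii) $U[f]$ is nondecreasing in $f$ and in $t$. It does not depend on $t$ if $v=0$.\\
iii) $U[f+\A_\kappa h]=h+U[\tau_hf]$ for all $h\in\ell^\infty(\Z^d)$.\\
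iv) For deterministic $b\in\ell^\infty(\Z^d)$, the field $U[\varphi+b]$ has the law of $U[\varphi]+Gb$. The law of $U[\varphi](x,t)-vt$ does not depend on $(x,t)$.
\end{proposition}

\begin{proof}
The right-hand side of~\eqref{eq:spring} is Lipschitz on $\ell^\infty$, and it becomes order preserving after a multiple of $g$ is added. Picard iteration therefore gives existence, uniqueness, measurable dependence on $f$ and the comparison principle for the initial value problem. The latter is the no-passing rule of~\cite{Middleton}.

Let $c_-=(\inf f-v)/\kappa$ and $c_+=(\sup f-v)/\kappa$. Then $vt+c_-$ is a subsolution and $vt+c_+$ is a supersolution. If $g$ is any supersolution, the bounded function $\tilde g=g-vt-c_-$ satisfies $\tilde g_t\ge-\A_\kappa\tilde g$. Hence $\tilde g(x,t)\ge-e^{-\kappa(t-s)}\sup|\tilde g|$ for all $s<t$, that is, $g\ge vt+c_-$. The solutions that start from $vt+c_-$ at time $t=-n$ thus increase with $n$ and stay below every supersolution. Their limit $U[f]$ is a solution by dominated convergence. This proves i) and the monotonicity in $f$.

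A time shift by $s$ maps the solutions for $f$ onto those for $f+\kappa vs$ and preserves their order. So $U[f](x,t+s)=U[f+\kappa vs](x,t)$, which completes ii). Likewise $g\mapsto g+h$ maps the solutions for $\tau_hf$ onto those for $f+\A_\kappa h$, which gives iii). The first part of iv) is iii) with $h=Gb$. The second follows by taking $b=\kappa vs$ and using translation invariance in $x$.
\end{proof}

We abbreviate $u[f]=U[f](0,0)$. The mean force in the spring is
\[
F_\kappa(v)=-\kappa\,\E u[\varphi]\in[v-M,v+M].
\]
The case $v=0$ is that of quasistatic pulling, which holds the interface at its depinning threshold.

\section{Roughness of the interface}

\subsection{A bound for arbitrary elasticity}

Choose $e\in\Z^d$ such that $\sum_{e\cdot z\ne0}J(z)\ge1/2$; the vector $(1,m,\dots,m^{d-1})$ will do for large $m$. For integers $k\ge0$ define the layers and slabs
\[
L_k=\{x:|e\cdot x|=k\},\qquad Q_k=\{x:|e\cdot x|\le k\}.
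\]
We first show that a deformation outside $Q_k$ turns the uniform force $\kappa$ into a force of order at least $\sqrt\kappa$ on the outermost layer.

\begin{proposition}\label{prop:barrier}
For every $k\ge0$ there is $h_k\colon\Z^d\to[0,1]$ that vanishes on $Q_k$ and satisfies
\begin{equation}\label{eq:barrier}
q_k:=\kappa-\A_\kappa h_k\ge\tfrac12\sqrt\kappa\,\one_{L_k}.
\end{equation}
Moreover, $G\one_{L_k}(0)\le2/\sqrt\kappa$.
\end{proposition}

\begin{proof}
Let $s=1/(1+\kappa)$. Consider the random walk with steps distributed according to $J$ that is killed before each step with probability $1-s$. Let $h_k(x)$ be the probability that the walk started at $x$ is never in $Q_k$. Conditioning on the first step shows that $q_k=0$ outside $Q_k$, and that $q_k(x)$ equals $1+\kappa$ times the probability of no return to $Q_k$ if $x\in Q_k$.

Let $X_i$ be the product of $e$ with the displacement after $i$ steps of the walk without killing, and put
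\[
p=\sum_{n\ge0}s^n\,\P(X_1,\dots,X_n>0),\qquad p'=\sum_{n\ge0}s^n\,\P(X_1,\dots,X_n\ge0).
\]
A walk that starts in $L_k$ and stays strictly on the outer side of its starting hyperplane does not return to $Q_k$. Hence $q_k\ge(1+\kappa)(1-s)p=\kappa p$ on $L_k$.

We bound $p$ by a classical argument from fluctuation theory~\cite[Chapter XII]{Feller}. Split a path of length $n$ at the last time at which it attains its minimum, and reverse the first part. Since the steps are symmetric, summation over $n$ gives $pp'=1/(1-s)$. Conditioning on the first step gives $p\ge s\,\P(X_1>0)\,p'\ge sp'/4$. Thus $p^2\ge s/(4(1-s))=1/(4\kappa)$, which proves~\eqref{eq:barrier}. The last claim follows from $Gq_k(0)=1-h_k(0)=1$.
\end{proof}

\begin{theorem}[Bound on the roughness]\label{thm:rough}
For all $\kappa\in(0,1]$, $v\ge0$ and $r\ge0$,
\begin{equation}\label{eq:rough}
\P\bigl(|u[\varphi]-\E u[\varphi]|\ge rM\kappa^{-3/4}\bigr)\le2e^{-r^2/48}.
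\end{equation}
\end{theorem}

\begin{proof}
\textit{i) Passing to the inverse function.} Instead of the height we study the displacement of the spring that is needed to bring the interface past the origin,
\[
W[f]=\inf\{s\in\R:u[f+\kappa s]>0\}.
\]
By Proposition~\ref{prop:least}, $W$ is finite and nonincreasing in $f$, and
\begin{equation}\label{eq:W}
W[f+\kappa s]=W[f]-s,\qquad W[f+\A_\kappa h]=W[\tau_hf]\quad\text{if }h(0)=0.
\end{equation}
The event $\{u[\varphi+b+\kappa s]>0\}$ contains $\{W[\varphi+b]<s\}$ and is contained in $\{W[\varphi+b]\le s\}$. Proposition~\ref{prop:least}~iv) therefore shows that
\begin{equation}\label{eq:lawW}
W[\varphi+b]\quad\text{has the law of}\quad-u[\varphi]-Gb(0).
\end{equation}
In particular $W=W[\varphi]$ satisfies $|W-\E W|\le2M/\kappa$. By Chernoff's bound it suffices to prove that
\begin{equation}\label{eq:mgf}
\log\E e^{\lambda(W-\E W)}\le12M^2\kappa^{-3/2}\lambda^2\qquad\text{for all }\lambda\in\R.
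\end{equation}
Put $\gamma=4M|\lambda|/\sqrt\kappa$. If $\gamma>1$, the left-hand side is at most $2M|\lambda|/\kappa\le8M^2\kappa^{-3/2}\lambda^2$. We may thus assume that $\gamma\le1$.

\textit{ii) Revealing one layer.} Let $\F_k$ be generated by the functions $\varphi(x,\cdot)$ with $x\in Q_k$, and let $\F_{-1}$ be trivial. Write
\[
Z=e^{\lambda W},\qquad Z_k[b]=\E\bigl(e^{\lambda W[\varphi+b]}\,\big|\,\F_k\bigr),\qquad Z_k=Z_k[0],\qquad b_k=2M\one_{L_k}.
\]
If $\varphi'$ arises from $\varphi$ by resampling the layer $L_k$ independently, then $\varphi'-b_k\le\varphi\le\varphi'+b_k$. We apply the monotone function $e^{\lambda W[\cdot]}$ and condition on $\F_k$. This shows that $Z_k$ lies between $Z_{k-1}[-b_k]$ and $Z_{k-1}[b_k]$. Consequently
\begin{equation}\label{eq:condvar}
\E\bigl((Z_k-Z_{k-1})^2\,\big|\,\F_{k-1}\bigr)\le\tfrac14D_k^2,\qquad D_k:=\bigl|Z_{k-1}[b_k]-Z_{k-1}[-b_k]\bigr|.
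\end{equation}

\textit{iii) Two bounds on $D_k$.} For $s\in\R$, the shift $\tau_{-sh_k}$ leaves the medium in $Q_k$ unchanged and preserves the law of the rest. Since $h_k(0)=0$, the identities~\eqref{eq:W} give
\[
Z_k[sq_k]=Z_k[s\kappa-s\A_\kappa h_k]=Z_k[s\kappa]=e^{-\lambda s}Z_k .
\]
By~\eqref{eq:barrier} we have $0\le b_k\le4M\kappa^{-1/2}q_k$. Hence both $Z_k[b_k]$ and $Z_k[-b_k]$ lie between $e^{-\gamma}Z_k$ and $e^\gamma Z_k$. We condition on $\F_{k-1}$ and use that $2\sinh t\le\frac{12}5t$ on $[0,1]$ to get
\begin{equation}\label{eq:Dsup}
D_k\le\tfrac{12}5\,\gamma\,Z_{k-1}.
\end{equation}
On the other hand, the difference that defines $D_k$ has a fixed sign, so its mean can be read off from~\eqref{eq:lawW}. As $|\lambda|Gb_k(0)\le\gamma$ by Proposition~\ref{prop:barrier}, and $\sum_kGb_k(0)=2M/\kappa$, we find
\begin{equation}\label{eq:Dmean}
\sum_{k\ge0}\E D_k=\sum_{k\ge0}2\sinh\bigl(|\lambda|Gb_k(0)\bigr)\,\E Z\le\frac{12}5\cdot\frac{2M|\lambda|}\kappa\,\E Z.
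\end{equation}

\textit{iv) Conclusion.} The martingale $Z_k$ is bounded away from $0$ and $\infty$ and converges to $Z$. Using $\log t\le t-1$ and then \eqref{eq:condvar}--\eqref{eq:Dmean}, we obtain
\begin{align*}
\E(Z\log Z)-\E Z\log\E Z&=\sum_{k\ge0}\E\Bigl(Z_k\log\frac{Z_k}{Z_{k-1}}\Bigr)\le\sum_{k\ge0}\E\frac{(Z_k-Z_{k-1})^2}{Z_{k-1}}\\
&\le\tfrac35\,\gamma\sum_{k\ge0}\E D_k\le12M^2\kappa^{-3/2}\lambda^2\,\E Z.
\end{align*}
This says that the derivative of $\lambda^{-1}\log\E e^{\lambda W}$ is at most $12M^2\kappa^{-3/2}$ as long as $0<\gamma\le1$. The function tends to $\E W$ as $\lambda\to0$, and integration gives~\eqref{eq:mgf}. This last step is Herbst's argument~\cite{Ledoux}.
\end{proof}

\begin{remark}
The power $3/4$ cannot be lowered under our hypotheses. Let $d=1$ and $J(\pm1)=1/2$, and let $\varphi(x,y)=\pm M$ with independent fair signs that do not depend on $y$. Then $u[\varphi]$ has variance $M^2(1+\kappa)(2\kappa+\kappa^2)^{-3/2}$.
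\end{remark}

\subsection{Flatness for interactions of very long range}

In this section we slice the lattice by the first coordinate. A \emph{profile} is a bounded function on $\Z$, regarded as a function of $x_1$. On profiles, $\A$ acts through the kernel $j(k)=\sum_{z_1=k}J(z)$.

\begin{hypothesis}\label{hyp:long}
There are $a_0>0$ and $\Lambda\ge1$ with $\alpha\Lambda\le\alpha_0$ such that
\[
a_0|k|^{-1-\alpha}\le j(k)\le\Lambda a_0|k|^{-1-\alpha}\qquad\text{for }k\ne0.
\]
Here $\alpha_0\in(0,1/2]$ is an absolute constant, fixed in the proof of Proposition~\ref{prop:intervals}.
\end{hypothesis}

For $(-\Delta)^{\alpha/2}$, the kernel $j$ is that of the one-dimensional operator, a multiple of $\Gamma(|k|-\alpha/2)/\Gamma(|k|+1+\alpha/2)$~\cite{CRSTV}. In this case one can take for $\Lambda$ an absolute constant when $\alpha\le1$. The hypothesis then holds for all sufficiently small $\alpha$, independently of $d$.

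For $I\subset\Z$ let $\varphi_I=\varphi\one_{\{x_1\in I\}}$. We say that a profile $\psi$ \emph{compensates} $I$ if
\begin{equation}\label{eq:comp}
\P\bigl(u[f+\varphi_I]>a\bigr)\;\P\bigl(u[f+\varphi_I+t\psi]\le a\bigr)\le e^{1-t^2}
\end{equation}
for all $a\in\R$, all $t\ge0$, and all deterministic media $f$ that do not depend on $y$ where $x_1\in I$. In words, the randomness in $I$ is worth no more than the force $\psi$, whatever the medium is elsewhere.

\begin{proposition}\label{prop:rules}
The following assertions hold, with an absolute constant $C_*\ge1$.\\
i) The profile $2M\one_I$ compensates $I$. If $\psi$ compensates $I$, so does every larger profile.\\
ii) If $\psi$ compensates $I$, $0\notin I$, and the profile $h$ vanishes outside $I$, then $\psi-\A_\kappa h$ compensates $I$.\\
iii) Let $\Psi\ge0$ and $c_i>0$. If $c_i\Psi$ compensates $I_i$ for finitely many disjoint sets $I_i$, then $C_*(\sum_ic_i^2)^{1/2}\Psi$ compensates their union.
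\end{proposition}

\begin{proof}
\textit{i)} For $t\le1$ there is nothing to prove. For $t\ge1$ we have $\varphi_I\le M\one_I\le\varphi_I+2Mt\one_I$, so one of the two probabilities vanishes. The second claim follows from the monotonicity of $u$.

\textit{ii)} Since $h(0)=0$ and $\tau_{-th}f=f$, Proposition~\ref{prop:least}~iii) gives
\[
u[f+\varphi_I+t(\psi-\A_\kappa h)]=u[f+\tau_{-th}\varphi_I+t\psi],
\]
and $\tau_{-th}\varphi_I$ has the law of $\varphi_I$.

\textit{iii)} Let $I$ be the union and fix $f$, $a$ and $T>0$. Let $Y$ be the length of the interval $\{s\in[0,T]:u[f+\varphi_I+s\Psi]\le a\}$. Denote by $\P_i$ and $\E_i$ the probability and expectation over $\varphi_{I_i}$ alone. Applying~\eqref{eq:comp} with the medium $f+\varphi_{I\setminus I_i}+s\Psi$, we get
\[
\P_i(Y<s)\,\P_i(Y>s+c_it)\le e^{1-t^2}\qquad(s\in\R,\ t\ge0).
\]
By continuity of the right-hand side, the strict inequalities may be replaced by weak ones. Taking $s$ or $s+c_it$ to be a median, we see that $Y$ deviates from this median by $c_it$ with $\P_i$-probability at most $4e^{1-t^2}$. Hence $\E_ie^{\lambda(Y-\E_iY)}\le e^{Cc_i^2\lambda^2}$ for all $\lambda$, with $C$ absolute.

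Now reveal the sets $I_i$ one after another. By Jensen's inequality the increments of the Doob martingale of $Y$ obey the same conditional bounds. For an independent copy $Y'$ we conclude that $\E e^{\lambda(Y-Y')}\le\exp(2C\lambda^2\sum c_i^2)$. Therefore
\begin{align*}
\P\bigl(u[f+\varphi_I]>a\bigr)\,\P\bigl(u[f+\varphi_I+T\Psi]\le a\bigr)&\le\P(Y'=0,\,Y=T)\\
&\le\exp\Bigl(-\frac{T^2}{8C\sum c_i^2}\Bigr).\qedhere
\end{align*}
\end{proof}

Rule iii) gains a square root only when one profile serves many sets at once. When $\alpha$ is small, rule ii) spreads a force so widely that neighboring intervals can share a profile. We put $N=\lceil(8C_*)^4\rceil$, $\br k=1+|k|$ and $w(k)=\br k^{-7/8}$. For a finite interval $I\subset\Z$ we define
\[
\psi_I=0\quad\text{on }I,\qquad\psi_I(k)=\dist(k,I)^{-7/8}\quad\text{for }k\notin I .
\]

\begin{proposition}\label{prop:intervals}
Under Hypothesis~\ref{hyp:long} we have
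\begin{equation}\label{eq:superharm}
\A w(k)\ge\frac{a_0}{4\alpha}\br k^{-\alpha}w(k)\qquad(k\in\Z).
\end{equation}
Moreover, every interval $I$ with $N^n$ points that does not contain $0$ is compensated by $m_n\psi_I$, where $m_n=2M\Lambda(2C_*\sqrt N)^n$.
\end{proposition}

\begin{proof}
In this proof $C$ is absolute. Consider the sum $\A w(k)=\sum_zj(z)(w(k)-w(k+z))$. For $|z|\ge4\br k$ we have $w(k+z)\le w(k)/2$. Since $\alpha\le1/2$, these terms contribute at least $\frac{a_0}{2\alpha}\br k^{-\alpha}w(k)$. The negative terms have $|k+z|<|k|$. For those with $|z|\le|k|/2$ we use $|w(k)-w(k+z)|\le C|z|w(k)/\br k$. For the others we use $j(z)\le C\Lambda a_0\br k^{-1-\alpha}$ and $\sum_{|m|\le|k|}w(m)\le C\br kw(k)$. In total the negative terms amount to at most $C\Lambda a_0\br k^{-\alpha}w(k)$ in absolute value. This proves~\eqref{eq:superharm} if $\alpha_0$ is small.

The second claim is proved by induction. If $I$ is a single point, take $h=2M\one_I/\sum_{z\ne0}j(z)$. Then $2M\one_I-\A_\kappa h\le2M\Lambda\psi_I$, and rules i) and ii) apply.

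Now let $I$ consist of $N$ consecutive intervals $I_i$ with $\ell=N^n$ points each, and put $\Psi=\max_i\psi_{I_i}$. By the induction hypothesis and rule iii), $C_*\sqrt N\,m_n\Psi$ compensates $I$. It thus suffices to find a profile $h$ that vanishes outside $I$ and satisfies
\begin{equation}\label{eq:sweep}
\Psi-\A_\kappa h\le2\psi_I .
\end{equation}
Let $D(m)=\dist(m,\Z\setminus I)$, and let $P$ be the set of those endpoints $p$ of the intervals $I_i$ for which $D(p)\ge\ell$. If $k\in I\setminus I_i$, the point of $I_i$ nearest to $k$ belongs to $P$. Hence $\Psi\le2\sum_{p\in P}w(\cdot-p)$ on $I$, while $\Psi=\psi_I$ outside $I$. Define
\[
h=\frac{8\alpha}{a_0}(N\ell)^\alpha\,\one_I\sum_{p\in P}w(\cdot-p).
\]
The cutoff $\one_I$ can only increase $\A h$ on $I$, and $\br{k-p}\le N\ell$ there. So~\eqref{eq:superharm} gives $\A_\kappa h\ge\Psi$ on $I$. For $k\notin I$ and $m\in I$ we have $|m-k|^{-1-\alpha}\le\psi_I(k)D(m)^{-1/8-\alpha}$, and therefore
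\[
-\A_\kappa h(k)=\sum_{m\in I}j(m-k)h(m)\le8\alpha\Lambda(N\ell)^\alpha\psi_I(k)\sum_{p\in P}\sum_{m\in I}D(m)^{-1/8-\alpha}w(m-p).
\]
In the inner sum, $D(m)\ge\ell/2$ or $|m-p|\ge\ell/2$. That sum is thus at most
\[
C\ell^{-1/8-\alpha}(N\ell)^{1/8}+C\ell^{-7/8}(N\ell)^{7/8-\alpha}\le CN\ell^{-\alpha}.
\]
As $P$ has at most $2N$ elements, $-\A_\kappa h\le C\alpha\Lambda N^3\psi_I$ outside $I$. We fix $\alpha_0$ so small that also $C\alpha_0N^3\le1$, and~\eqref{eq:sweep} follows.
\end{proof}

\begin{theorem}[Flatness of the interface]\label{thm:flat}
Under Hypothesis~\ref{hyp:long}, for all $\kappa\in(0,1]$, $v\ge0$ and $r\ge0$,
\[
\P\bigl(|u[\varphi]-\E u[\varphi]|\ge r\bigr)\le Ce^{-cr^2}.
\]
\end{theorem}

\begin{proof}
By~\eqref{eq:superharm} we have $\one_{\{0\}}\le C\A_\kappa w$, and hence $G\one_{\{0\}}\le Cw$. Since $G$ is a convolution with an even kernel, $G\psi(0)\le C\sum_kw(k)\psi(k)$ for every profile $\psi\ge0$.

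Choose $n_1$, depending on $\kappa$, so that $G\one_{\{|k|\ge N^{n_1}\}}(0)\le1$, and let $I_*=\{0\}\cup\{|k|\ge N^{n_1}\}$. For $0\le n<n_1$ divide $\{N^n\le|k|<N^{n+1}\}$ into a family $\mathcal I_n$ of $2(N-1)$ intervals with $N^n$ points. Put
\[
\Psi=2M\one_{I_*}+\sum_{n<n_1}2^nm_n\sum_{I\in\mathcal I_n}\psi_I .
\]
Then $\Psi$ compensates $I_*$, and $2^{-n}\Psi$ compensates each $I\in\mathcal I_n$. By rule iii), the profile $\psi=2C_*\sqrt N\,\Psi$ compensates $\Z$.

From $\sum_kw(k)w(k-p)\le C\br p^{-3/4}$ we get $G\psi_I(0)\le CN^{-3n/4}$ for $I\in\mathcal I_n$. Hence
\[
G\psi(0)\le C+C\sum_{n\ge0}\bigl(4C_*N^{-1/4}\bigr)^n\le C,
\]
uniformly in $\kappa$ and $v$. By~\eqref{eq:comp} with $f=0$ and Proposition~\ref{prop:least}~iv),
\[
\P(u[\varphi]>a)\,\P(u[\varphi]\le a-Ct)\le e^{1-t^2}\qquad(a\in\R,\ t\ge0).
\]
As before, this gives a Gaussian tail about the median, and hence about the mean.
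\end{proof}

\begin{remark}
Some restriction on $\alpha$ is necessary, since~\eqref{eq:larkin} diverges as $\kappa\to0$ when $\alpha\ge d/2$. Our argument does not reach the whole predicted range $\alpha<d/2$.
\end{remark}

\section{Stick-slip behavior}

From now on let $\mu=1/4$. Under Hypothesis~\ref{hyp:long}, all that follows also holds with $\mu=1$. We set
\[
\eps(\kappa)=\kappa^\mu\sqrt{\log(2/\kappa)},\qquad\omega(x)=|x|^{\alpha/2}.
\]
Since $|\omega(x+z)-\omega(x)|\le\omega(z)$ and $\sum_zJ(z)\omega(z)<\infty$, we have $|\A\omega|\le C$. The same bound holds for the minimum of $\omega$ and a constant.

\subsection{Approximate travelling solutions}

For a deterministic function $h$ with $h/(1+\omega)$ bounded, define
\[
V^h=V^h_{\kappa,v}=h+U[\tau_h\varphi+F_\kappa(v)],\qquad\xi^h=V^h-h-vt .
\]
We omit the superscript if $h=0$. The function $V^h$ solves
\begin{equation}\label{eq:V}
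V^h_t=-\A V^h+\varphi(x,V^h)+F_\kappa(v)-\kappa\xi^h+\A h .
\end{equation}
By Proposition~\ref{prop:least}, each $\xi^h(x,t)$ has the law of $u[\varphi]-\E u[\varphi]$, and
\begin{equation}\label{eq:crude}
|\xi^h|\le2M/\kappa,\qquad0\le V_t\le v+8M/\kappa,\qquad\E V_t=v .
\end{equation}
The upper bound on $V_t$ follows from~\eqref{eq:V}, and the last identity from $\E V=vt$. The results of Section~3 show that the error $\kappa\xi^h$ in~\eqref{eq:V} is small on very large sets.

\begin{proposition}\label{prop:sup}
For $R\ge1$ and $\eta>0$,
\[
\P\bigl(\kappa|\xi^h(x,t)|>\eta\text{ for some }(x,t)\text{ with }\omega(x)\le R,\ v|t|\le R\bigr)\le CR^Ce^{-c\eta^2\kappa^{-2\mu}}.
\]
In particular there is $C_1$ such that this probability is at most $1/4$ for $R=112M\kappa^{-3}$ and $\eta=C_1\eps(\kappa)$.
\end{proposition}

\begin{proof}
We may assume that $\eta\ge2\kappa$, since otherwise the bound is trivial for large $C$. If $v=0$, then $\xi^h$ does not depend on $t$. If $v>0$, the monotonicity of $V^h$ in time gives $\xi^h(x,i/v)-1\le\xi^h(x,t)\le\xi^h(x,(i+1)/v)+1$ for $i\le vt\le i+1$. It therefore suffices to have $\kappa|\xi^h|\le\eta/2$ at $CR^{1+2d/\alpha}$ fixed points. We apply Theorem~\ref{thm:rough} or Theorem~\ref{thm:flat} at each of them.
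\end{proof}

We use the comparison principle in the following form.

\begin{proposition}[First contact]\label{prop:contact}
Let $g^\pm$ be continuously differentiable in $t\in[t_0,t_1]$, with $g^\pm/(1+\omega)$ bounded, and let
\[
g^\pm_t=-\A g^\pm+\varphi(x,g^\pm)+f^\pm(x,t).
\]
Suppose that $g^+-g^-$ is positive at time $t_0$ and tends to $\infty$ as $|x|\to\infty$, uniformly in $t$. Then either $g^+>g^-$ everywhere, or there is a point $(x,t)$ at which $g^+=g^-$ and $f^+\le f^-$.
\end{proposition}

\begin{proof}
The difference $g^+-g^-$ can vanish only at finitely many sites. If it vanishes, it does so at a first time $t>t_0$, at some site $x$. There $(g^+-g^-)_t\le0$ and $-\A(g^+-g^-)\ge0$. We subtract the two equations.
\end{proof}

\subsection{Existence of a threshold force and of a kinetic relation}

The first of the next three estimates is a quantitative version of the overtaking argument in~\cite{DB}.

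\begin{proposition}\label{prop:compare}
Let $\kappa,\kappa'\in(0,1]$ with $\kappa/2\le\kappa'\le2\kappa$.\\
i) If $v\ge0$, $v'>0$ and $v'\ge(1+\kappa^2)v$, then $F_\kappa(v)\le F_{\kappa'}(v')+C\eps(\kappa)$.\\
ii) If $0<v<v'$, then $F_\kappa(v')\le F_\kappa(v)+(1-v/v')(v'+8M/\kappa)$.\\
iii) If $v>0$, then $F_\kappa(v)\le F_\kappa(0)+C\eps(\kappa)+Cv\kappa^{-d/\alpha}$.
\end{proposition}

\begin{proof}
\textit{i)} Take $g^+=V^{\kappa\omega}_{\kappa,v}$ and $g^-=V_{\kappa',v'}$, and denote their fluctuations by $\xi^\pm$. Then
\[
g^+-g^-=\kappa\omega-(v'-v)t+\xi^+-\xi^-,\qquad|\xi^+-\xi^-|\le6M/\kappa .
\]
Let $T=7M/(\kappa(v'-v))$. The difference is positive at time $-T$ and negative at $(0,T)$. By Proposition~\ref{prop:contact} there is a point of contact with $|t|\le T$ at which
\[
F_\kappa(v)-\kappa\xi^++\kappa\A\omega\le F_{\kappa'}(v')-\kappa'\xi^- .
\]
This point satisfies $\omega(x)\le13M\kappa^{-2}$ and $v'|t|\le14M\kappa^{-3}$. By Proposition~\ref{prop:sup}, with probability at least $1/2$ both $\kappa|\xi^+|$ and $\kappa'|\xi^-|$ are at most $C\eps(\kappa)$ at all such points. The claim is deterministic, so it follows.

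\textit{ii)} Let $F'=F_\kappa(v')-(1-v/v')(v'+8M/\kappa)$. By~\eqref{eq:crude}, the function $V_{\kappa,v'}(x,tv/v')$ is a supersolution of~\eqref{eq:spring} with speed $v$ and medium $\varphi+F'$. It therefore lies above $U[\varphi+F']$. Taking expectations at $(0,0)$ gives $0\ge(F'-F_\kappa(v))/\kappa$.

\textit{iii)} Let $B=\{x:|x|\le\kappa^{-1/\alpha}\}$ and $\rho=C_1\eps(\kappa)/\kappa$. Fix a smooth function $\chi$, supported in the unit ball, with $0\le\chi\le\chi(0)=1$, and put
\[
h(x)=\rho\bigl(6\chi(\kappa^{1/\alpha}x)-3\bigr)-\min\{\kappa\omega(x),4M/\kappa\}.
\]
By Hypothesis~\ref{hyp:J} and a second order Taylor expansion, $|\A[\chi(\kappa^{1/\alpha}\cdot)]|\le C\kappa$. Thus $\A_\kappa h\le C_2\eps(\kappa)$ for some constant $C_2$. By Proposition~\ref{prop:least}~iii), $g_1=V^h_{\kappa,0}$ is the least bounded function with
\begin{equation}\label{eq:static}
\A_\kappa g\ge\varphi(x,g)+F_\kappa(0)+\A_\kappa h .
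\end{equation}
The function $g_2=V_{\kappa,v}(\cdot,0)$ satisfies $\A_\kappa g_2=\varphi(x,g_2)+F_\kappa(v)-V_t(\cdot,0)$. By~\eqref{eq:crude}, Markov's inequality and Proposition~\ref{prop:sup}, with probability at least $1/4$ we have
\[
V_t(\cdot,0)\le4v|B|\ \text{ on }B,\qquad|g_1-h|\le\rho\ \text{ and }\ |g_2|\le\rho\ \text{ on }\{\omega\le4M\kappa^{-2}\}.
\]
Fix such a realization. Then $g_1\le g_2$ outside $B$. Indeed, there we have $g_1\le-2\rho\le g_2$ if $\omega\le4M\kappa^{-2}$, and $g_1\le-2M/\kappa\le g_2$ otherwise.

Suppose that $F_\kappa(v)\ge F_\kappa(0)+C_2\eps(\kappa)+4v|B|$. Then $g_2$ satisfies~\eqref{eq:static} on $B$, and so $\min\{g_1,g_2\}$ satisfies it everywhere. Minimality gives $g_1\le g_2$, which contradicts $g_1(0)\ge2\rho>g_2(0)$. Since $|B|\le C\kappa^{-d/\alpha}$, the proof is complete.
\end{proof}

\begin{theorem}[Convergence of the spring force]\label{thm:kinetic}
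The limit $\bar F(v)=\lim_{\kappa\to0}F_\kappa(v)$ exists for all $v\ge0$ and is nondecreasing in $v$. With $F^*=\bar F(0)$ we have, for all $\kappa\in(0,1]$,
\begin{align}
|F_\kappa(v)-\bar F(v)|&\le C\bigl(\eps(\kappa)+\kappa^2v\bigr),\label{eq:rate}\\
\bar F(v)-F^*&\le C\bigl(\eps(\kappa)+v\kappa^{-d/\alpha}\bigr).\label{eq:holder}
\end{align}
\end{theorem}

\begin{proof}
Let $\kappa,\kappa'$ be as in Proposition~\ref{prop:compare}. If $v>0$, we apply i) with $v'=(1+\kappa^2)v$ and then ii) with stiffness $\kappa'$. If $v=0$, we apply i), then iii) with stiffness $\kappa'$ and speed $v'$, and let $v'\to0$. In both cases
\[
F_\kappa(v)\le F_{\kappa'}(v)+C\bigl(\eps(\kappa)+\kappa^2v\bigr).
\]
The roles of $\kappa$ and $\kappa'$ can be exchanged. Summation over the stiffnesses $2^{-i}\kappa$ gives the existence of the limit and~\eqref{eq:rate}. Monotonicity follows from i) as $\kappa\to0$, and~\eqref{eq:holder} follows from iii) and~\eqref{eq:rate}.
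\end{proof}

In terms of $\ell=\kappa^{-1/\alpha}$, we have shown that $|F_\kappa(0)-F^*|\le C\ell^{-\alpha\mu}\sqrt{\log(2\ell)}$. This is the bound $\nu\le4/\alpha$. Under Hypothesis~\ref{hyp:long} it becomes $\nu\le1/\alpha$, where $1/\alpha$ is the mean-field value.

We now return to the motion at constant force. For the rest of the paper $g$ is the solution of~\eqref{eq:model} in $\ell^\infty(\Z^d)$. By comparison, $|g|\le(M+|F|)t$.

\begin{theorem}[The effective kinetic relation]\label{thm:speed}
Let $v\ge0$. If $F>\bar F(v)$, then $\liminf_{t\to\infty}g(0,t)/t\ge v$ almost surely. If $F<\bar F(v)$, then $\limsup_{t\to\infty}g(0,t)/t\le v$ almost surely.
\end{theorem}

\begin{proof}
Here the constants may also depend on $F$, $v$ and $F-\bar F(v)$. Let $F>\bar F(v)$. For $T\in\N$ put $\kappa=T^{-1/2}$ and $h=-3M/\kappa-\kappa\omega$, and apply Proposition~\ref{prop:contact} to $g^+=g$ and $g^-=V^h_{\kappa,v}$ on $[0,T]$. If contact occurs, there is a point with $\omega(x)\le CT^{3/2}$ at which
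\[
F\le F_\kappa(v)-\kappa\xi^h+C\kappa .
\]
For large $T$ this requires $\kappa|\xi^h|>(F-\bar F(v))/2$. By Proposition~\ref{prop:sup} the probability of that is at most $CT^Ce^{-cT^\mu}$, which is summable. Hence, almost surely, for all large $T$ and all $t\le T$,
\[
g(0,t)\ge V^h(0,t)\ge vt-5M\sqrt T .
\]
We take $T=\lceil t\rceil$. For $F<\bar F(v)$ the same argument applies to $g^+=V^{-h}_{\kappa,v}$ and $g^-=g$.
\end{proof}

\section{Power laws on both sides of the depinning transition}

For $\delta\in(0,1/2]$ define
\[
\kappa_\delta=\bigl(\delta\,|\log\delta|^{-1/2}\bigr)^{1/\mu}<1 .
\]
This is the stiffness at which the spring force is accurate to within $\delta$. Indeed,
\begin{equation}\label{eq:scale}
\eps(\kappa_\delta/r)\le C\delta\,r^{-\mu/2}\qquad(r\ge1).
\end{equation}
Below the threshold we construct a stationary barrier as a minimum of local supersolutions, as in~\cite{DDS}. The pieces are interfaces held by weaker and weaker springs.

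\begin{theorem}[Stopping distance below the threshold]\label{thm:below}
There is a constant $r_0$ such that, for $\delta\in(0,1/2]$, $F=F^*-\delta$ and $r\ge r_0$,
\[
\P\Bigl(\sup_{t\ge0}g(0,t)>r\delta/\kappa_\delta\Bigr)\le\exp\bigl(-cr^{2\mu}|\log\delta|\bigr).
\]
In particular
\[
\E\sup_{t\ge0}g(0,t)\le C\delta^{-3}|\log\delta|^2 .
\]
Under Hypothesis~\ref{hyp:long} this expectation is at most $C|\log\delta|^{1/2}$.
\end{theorem}

\begin{proof}
Let $\eta=\delta/4$. For $i\ge0$ put
\[
\kappa_i=2^{-i}\kappa_\delta/r,\qquad h_i=2\eta/\kappa_i+\kappa_i\omega,\qquad g_i=V^{h_i}_{\kappa_i,0}=h_i+\xi_i .
\]
By~\eqref{eq:rate} and~\eqref{eq:scale}, we have $|F_{\kappa_i}(0)-F^*|+|\A h_i|\le\eta$ for all $i$ if $r_0$ is large. Consider the event that, for every $i$, the bound $\kappa_i|\xi_i|\le\eta$ holds on $B_i=\{\omega\le16M\kappa_i^{-2}\}$. By Proposition~\ref{prop:sup} it fails with probability at most
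\[
\sum_{i\ge0}C\bigl(2^ir/\kappa_\delta\bigr)^C\exp\bigl(-c(2^ir)^{2\mu}|\log\delta|\bigr)\le\exp\bigl(-\tfrac c2\,r^{2\mu}|\log\delta|\bigr),
\]
again for large $r_0$. We assume that the event occurs.

Then $g_i\ge\eta/\kappa_i$ on $B_i$, and by~\eqref{eq:crude} the same holds outside $B_i$. Each $g_i$ tends to $\infty$ as $|x|\to\infty$. Therefore the minimum $\bar g=\min_ig_i$ is attained at every site, is positive, and tends to $\infty$ as $|x|\to\infty$. Suppose that it is attained at $x$ by the index $i$. From $g_i(x)\le g_{i+1}(x)$ and~\eqref{eq:crude} we get
\[
\tfrac12\kappa_i\omega(x)\le(2\eta+6M)/\kappa_i ,
\]
so that $x\in B_i$. Equation~\eqref{eq:V} now gives
\[
\A\bar g(x)\ge\A g_i(x)\ge\varphi(x,\bar g(x))+F^*-2\eta>\varphi(x,\bar g(x))+F .
\]
By Proposition~\ref{prop:contact}, $g<\bar g$ for all times. Finally, $\bar g(0)\le g_0(0)\le3\eta/\kappa_0\le r\delta/\kappa_\delta$. The bounds on the expectation follow by integration in $r$.
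\end{proof}

\begin{theorem}[Velocity above the threshold]\label{thm:above}
For $\delta\in(0,1/2]$ and $F=F^*+\delta$, almost surely,
\[
\liminf_{t\to\infty}\frac{g(0,t)}t\ge c\,\delta^{1+4d/\alpha}\,|\log\delta|^{-2d/\alpha}.
\]
Under Hypothesis~\ref{hyp:long} the right-hand side can be replaced by $c\,\delta^{1+d/\alpha}|\log\delta|^{-d/(2\alpha)}$.
\end{theorem}

\begin{proof}
In~\eqref{eq:holder} take $\kappa=\kappa_\delta/r$ with a large constant $r$, and then $v=c\,\delta\kappa_\delta^{d/\alpha}$ with $c$ small. By~\eqref{eq:scale} we obtain $\bar F(v)\le F^*+\delta/2<F$, and Theorem~\ref{thm:speed} applies.
\end{proof}

The last two theorems show that the limit $F^*$ of the quasistatic spring force is the depinning threshold of~\eqref{eq:model}, and that $\beta\le1+4d/\alpha$.

\end{document}
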